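\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\on}{\ \mathrm{on}\ }
\newcommand{\LK}{L_{K(1)}}

\begin{document}

\title{Bott stability for singular arithmetic schemes}
\author{Claude}
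\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lichtenbaum--Quillen conjecture holds up to a fixed power of
the Bott element for every separated scheme of finite type over $\Z$ with smooth
generic fiber, at every prime and for arbitrary singularities in positive
characteristic. For affine local complete intersections we prove a converse:
such a power exists at $p$ if and only if the $p$-adic generic fiber is smooth.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a scheme of finite type over $\Z$ and let $p$ be a prime. By theorems
of Thomason \cite{Th85, TT90} and Bhatt--Clausen--Mathew \cite{BCM}, inverting
the Bott element in $K_*(X;\Z/p)$ produces a theory which is computed by the
\'etale cohomology of $X[1/p]$. If $p$ is invertible on $X$, or if $X$ is
regular, the localization map is bijective in large degrees. This is the
Lichtenbaum--Quillen conjecture, now a theorem. It can fail once $X$ has
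singular points of characteristic $p$.

In this paper we study the weaker statement which Thomason \cite{Th86} called
\emph{Bott stability}, namely that the failure is annihilated by a single power
of the Bott element. We prove it for all models of smooth varieties, and we
determine exactly when it holds for affine local complete intersections.

\subsection{What is Bott stability?}

\begin{notation}[The Bott element]
Let $v$ be the Adams self-map of the Moore spectrum $\Sph/p$. It has degree
$2p-2$ for odd $p$ and degree $8$ for $p=2$, and it acts on $E/p$ for every
spectrum $E$, with $(E/p)[1/v]\simeq (\LK E)/p$. We write $K(X\on p)$ for the
fiber of $K(X)\to K(X[1/p])$.
\end{notation}

\begin{definition}[Bott stability]\label{def:stable}
A spectrum $E$ is \emph{Bott stable} if there is an $N$ such that, for all
$i\geq N$, the map $\pi_i(E/p)\to\pi_i((E/p)[1/v])$ is surjective and its kernel
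is killed by $v^N$. A scheme $X$ is \emph{Bott stable at $p$} if $K(X)$ is Bott
stable.
\end{definition}

There are three basic situations in which this is known.

\begin{example}[$p$ invertible]
Bott stability was proved by Thomason \cite{Th86}, following \cite{DFST}, for
regular $\Z[1/p]$-schemes satisfying mild hypotheses. The norm residue theorem
now gives bijectivity in large degrees for all schemes of finite type over
$\Z[1/p]$, cf.~\cite{RO, CM}.
\end{example}

\begin{example}[Regular schemes]
If $X$ is regular, d\'evissage \cite{Quillen} identifies $K(X\on p)$ with the
$G$-theory of the special fiber. This is a $K(\F_p)$-module, so $v$ acts on it
by zero mod $p$. For the finer statement in syntomic cohomology, see \cite{BM}.
\end{example}

\begin{example}[$p$ nilpotent]\label{ex:nu}
If $p^n=0$ on $X$, then $K(X)$ is a module over $K(\Z/p^n)$. One has
$\LK K(\Z/p^n)=0$ by \cite{BCM}, so $v$ is nilpotent in the ring spectrum
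$K(\Z/p^n)\otimes\mathrm{End}(\Sph/p)$. Thus we may set
\[
\nu(n)=\min\{N : v^N \text{ is nullhomotopic on } K(\Z/p^n)/p\}.
\]
Quillen's computation of $K(\F_p)$ gives $\nu(1)=1$. For $p\geq5$,
Antieau--Krause--Nikolaus \cite[Th.~1.8, Rem.~1.9]{AKN} prove that
\begin{equation}\label{eq:AKN}
\frac{p^n-1}{p-1}\ \leq\ \nu(n)\ \leq\ 2\cdot\frac{p^n-1}{p-1}.
\end{equation}
For $n\geq2$ the groups $K_i(\Z/p^n;\Z/p)$ are nonzero for infinitely many $i$
\cite{AKN}, so the kernel in Definition~\ref{def:stable} has to be allowed.
\end{example}

For any $X$, and more generally for any $\Z$-algebra spectrum, one has
\begin{equation}\label{eq:BCM}
\LK K(X\on p)=0
\end{equation}
by \cite{BCM, LMMT}. This says that each class in $K_*(X\on p;\Z/p)$ is killed by
some power of $v$, and the problem is whether one power works for all of them.
For a singular scheme of mixed characteristic neither of the last two arguments
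applies: d\'evissage fails, and the perfect complexes supported along $p$ are
not all killed by a fixed power of $p$.

\subsection{Results}

\begin{definition}[Rig-smoothness]
A scheme $X$ of finite type over $\Z$ or $\Z_p$ is \emph{rig-smooth at $p$} if
the generic fiber of $X$ is smooth at every point coming from
$X(\overline{\Z}_p)$. Equivalently, the closure of the nonsmooth locus of the
generic fiber contains no point of characteristic $p$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $X$ be a separated scheme of finite type over $\Z$ or $\Z_p$.
\begin{enumerate}
\item If $X$ is rig-smooth at $p$, then $X$ is Bott stable at $p$.
\item Conversely, if $X$ is an affine local complete intersection which is Bott
stable at $p$, then $X$ is rig-smooth at $p$.
\end{enumerate}
\end{theorem}

For instance, $\Z[x,y]/(xy-p^n)$ is Bott stable for every $n$, while
$\Z[x,y]/(xy)$ and $\Z[x]/(x^2)$ are Bott stable at no prime. We do not know
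whether (2) holds without the complete intersection hypothesis. Part (1) has the
following consequence.

\begin{corollary}\label{cor:structure}
Let $p$ be odd and let $X$ be as in Theorem~\ref{thm:main}(1). Then the
$\F_p[v]$-module $\bigoplus_{i\geq0}K_i(X;\Z/p)$ is the direct sum of a finitely
generated free module and a module killed by a power of $v$.
\end{corollary}

We deduce part (1) from a quantitative statement, which also applies to
noncommutative rings.

\begin{definition}[$a$-smoothness]\label{def:smooth}
Let $k$ be a commutative ring, let $R$ be an associative $k$-algebra, and put
$R^e=R\otimes^{\mathbb L}_kR^{\mathrm{op}}$. For $a\in\Z$, we call $R$
\emph{$a$-smooth over $k$} if the map of $R^e$-modules $a\cdot\id_R$ factors
through a perfect $R^e$-module.
\end{definition}

\begin{theorem}\label{thm:exponent}
Let $k$ be a regular noetherian ring of finite Krull dimension. Let $R$ be a left
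noetherian $k$-algebra which is $a$-smooth for a nonzero integer $a$ of $p$-adic
valuation $n$. Then $v^{\nu(n+1)+1}$ is nullhomotopic on $K(R\on p)/p$. In
particular, for $p\geq5$ the kernel and cokernel of
\[
K_*(R;\Z/p)\longrightarrow K_*(R[1/p];\Z/p)
\]
are killed by $v^{3p^n}$.
\end{theorem}

This applies to the group ring $\Z[G]$ of a finite group with $a=|G|$, and to a
hypersurface whose Jacobian ideal contains $a$. For $p\geq5$ the exponent $3p^n$
is optimal up to a factor of $3p$. Even among finite flat $\Z_p$-algebras, it is
optimal up to a factor depending only on $p$ (\S\ref{sec:lower}).

The closest earlier results are \eqref{eq:AKN} and \eqref{eq:BCM}, and we use
both. Geisser--Hesselholt \cite{GH} and Land--Tamme \cite{LT} bound the ordinary
torsion in various relative and birelative $K$-groups, one degree at a time. See
also \cite{Wei} for other comparison theorems on singular schemes. To our
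knowledge, bounds on Bott torsion which are uniform in the degree had not been
obtained for general singular models or for group rings.

The proof of Theorem~\ref{thm:exponent} rests on the singularity category of $R$,
which measures the failure of d\'evissage. It is annihilated by $a$, for the same
reason that differents annihilate singularity categories in the work of
Iyengar--Takahashi \cite{IT}. We show that an annihilation by $p^n$ can always be
promoted to an action of $\Z/p^{n+1}$, which brings us back to
Example~\ref{ex:nu}. For the converse, we deduce from the crystallinity theorem
of Hahn--Levy--Senger \cite{HLS} that Bott stability is a $p$-adically open
condition, and that it makes $K(1)$-local $\TC$ locally constant. A singular
point then gives a contradiction through its Milnor number.

\subsection*{Conventions}
$K$-theory is nonconnective, and tensor products are derived. A \emph{model} is a
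separated derived scheme $X$ over $\Z_p$ whose classical truncation is of finite
type and for which $\bigoplus_i\pi_i\mathcal O_X$ is coherent. We write
$X/p^m=X\otimes_{\Z_p}\Z/p^m$. Derived schemes are needed only in
\S\ref{sec:converse}, where they arise as zero loci of sections of vector
bundles.

\section{Some generalities on Bott stability}

In this section we show that Bott stability does not depend on the choice of
coefficients, and that it can be tested on $\TC$. Write $\Gamma E$ for the fiber
of $E\to\LK E$. If $F$ is a finite $p$-local spectrum of type $1$ with a
$v_1$-self-map $w$, then $\Gamma E\otimes F$ is the fiber of
$E\otimes F\to(E\otimes F)[1/w]$.

\begin{lemma}\label{lem:thick}
For $E,F,w$ as above, the following are equivalent.
\begin{enumerate}
\item $E$ is Bott stable.
\item For some $N$ and all $i\geq N$, the map
$\pi_i(E\otimes F)\to\pi_i((E\otimes F)[1/w])$ is surjective with kernel killed
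by $w^N$.
\item For some $N$ and all $i\geq N$, we have $w^N\pi_i(\Gamma E\otimes F)=0$.
\end{enumerate}
The Bott stable spectra form a thick subcategory. It contains $E$ whenever $E/p$
is bounded above, and whenever $v$ is nilpotent or invertible on $E/p$.
\end{lemma}

\begin{proof}
Let $T_i$ and $C_i$ be the kernel and cokernel of the map in (2). There are exact
sequences
\[
0\to C_{i+1}\to\pi_i(\Gamma E\otimes F)\to T_i\to0,
\]
and $w$ acts surjectively on $C_*$. So if a power of $w$ kills $C_i$ for all
large $i$, then $C_i=0$ for large $i$. This shows that (2) and (3) are
equivalent.

By \cite{HS}, any two $v_1$-self-maps of a finite spectrum of type $\geq1$ have a
common power, and every map between such spectra commutes with suitable powers of
their $v_1$-self-maps. Hence, for fixed $E$, the finite spectra $F$ of type
$\geq1$ satisfying (3) form a thick subcategory. By the thick subcategory theorem
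it contains either all spectra of type $1$ or none of them. Taking $F=\Sph/p$
gives the equivalence with (1). The remaining assertions follow from (3).
\end{proof}

\begin{lemma}\label{lem:TC}
Let $X$ be a model, or a separated scheme of finite type over $\Z$. If one of the
spectra $K(X)$, $K(X\on p)$, $\TC(X)$ is Bott stable, then so are the other two.
\end{lemma}

\begin{proof}
The scheme $X$ has finite Krull dimension, and the virtual cohomological
dimensions and $p$-ranks of its residue fields are bounded. By
\cite[Th.~1.1, 1.2]{CM}, the map
\[
K(X)\to L_1K(X)\times_{L_1\TC(X)}\TC(X)
\]
is therefore an isomorphism on mod $p$ homotopy in large degrees. The projection
from the target to $\TC(X)$ has $L_1$-local fiber. By Lemma~\ref{lem:thick},
$K(X)$ is Bott stable if and only if $\TC(X)$ is. The same argument applies to
$X[1/p]$, and $\TC(X[1/p])/p=0$, so $K(X[1/p])$ is always Bott stable. This gives
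the claim about $K(X\on p)$.
\end{proof}

Base change from $\Z$ to $\Z_p$ affects neither $\TC(X)/p$ nor rig-smoothness,
and it preserves local complete intersections. It thus suffices to prove
Theorem~\ref{thm:main} over $\Z_p$.

\section{Categories annihilated by a power of $p$}

In this section we bound the Bott torsion of a linear category on which $p^n$ is
naturally nullhomotopic. The following statement is a relative of the
Hopkins--Mahowald theorem, by which an $E_2$-ring with $p=0$ receives a map from
$\F_p$, cf.~\cite{ACB}. The proof constructs a system of higher homotopies in the
sense of Shamash and Eisenbud \cite{Shamash, Eisenbud}.

\begin{proposition}\label{prop:E2}
Let $H$ be an $E_2$-algebra over $\Z_{(p)}$ with $p^n=0$ in $\pi_0H$. Then there
is a map of $E_1$-algebras $\Z/p^{n+1}\to H$ over $\Z_{(p)}$.
\end{proposition}

\begin{proof}
Let $\Lambda=\Z_{(p)}[z]$. Let $B$ be the pushout, in $E_2$-algebras over
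$\Lambda$, of the two maps to $\Lambda$ from the free algebra on a class of
degree $0$ which send this class to $0$ and to $z$. Regard $H$ as a
$\Lambda$-algebra via $z\mapsto p^n$. A nullhomotopy of $p^n$ gives a map
$B\to H$.

We claim that $p\cdot\pi_jB=0$ for $j\geq2$. The base change of $B$ along
$z\mapsto0$ is the free $E_2$-algebra over $\Z_{(p)}$ on a class of degree $1$,
whose homotopy is $H_*(\Omega^2S^3;\Z_{(p)})$. This base change is also the cone
of $z$ on $B$, and $z$ acts by zero on $\pi_*B$. Hence $\pi_jB$ embeds in
$H_j(\Omega^2S^3;\Z_{(p)})$. By Cohen's computation \cite{Cohen}, the homology of
the Bockstein on $H_*(\Omega^2S^3;\F_p)$ is concentrated in degrees $0$ and $1$.
So $H_j(\Omega^2S^3;\Z_{(p)})$ is killed by $p$ for $j\geq2$, which proves the
claim.

Represent the underlying $E_1$-algebra of $B$ by a dg algebra over $\Lambda$. We
construct elements $y_j$ of degree $2j-1$, for $j\geq1$, with
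\[
dy_1=z,\qquad dy_j=p\sum_{0<i<j}y_iy_{j-i}\quad(j\geq2).
\]
The element $y_1$ exists because $z=0$ in $\pi_0B$. Suppose $y_1,\dots,y_{j-1}$
are given. Since they have odd degree and $z$ is central,
\[
d\Big(\sum_{0<i<j}y_iy_{j-i}\Big)
=zy_{j-1}-y_{j-1}z+p\!\!\sum_{r+s+t=j}\!\!y_ry_sy_t
-p\!\!\sum_{r+s+t=j}\!\!y_ry_sy_t=0.
\]
Thus $\sum y_iy_{j-i}$ is a cycle of degree $2j-2\geq2$, and $y_j$ exists by the
claim.

Let $Q$ be the free associative $\Lambda$-algebra on classes $x_j$ of degree
$2j-1$, with $dx_1=pz$ and $dx_j=\sum_{0<i<j}x_ix_{j-i}$ for $j\geq2$. Then
$x_j\mapsto py_j$ defines a map of dg algebras $Q\to B$, and hence a map
$Q\otimes_\Lambda\Z_{(p)}\to H$. It remains to identify the source. Filter $Q$ by
giving $x_j$ weight $j$. The graded piece of weight $l\geq1$ has a basis indexed
by the ordered partitions of $l$. Up to a shift, it is the tensor product of
$l-1$ copies of the complex $\Lambda\xrightarrow{1}\Lambda$, so it is acyclic for
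$l\geq2$. Therefore $Q$ is quasi-isomorphic to its subcomplex
$\Lambda x_1\to\Lambda$, and $Q\to\Lambda/(pz)$ is a quasi-isomorphism of dg
algebras. Hence $Q\otimes_\Lambda\Z_{(p)}\simeq\Z/p^{n+1}$.
\end{proof}

\begin{corollary}\label{cor:category}
Let $\mathcal C$ be a small, idempotent complete, $\Z_{(p)}$-linear stable
$\infty$-category. Suppose that $p^n\cdot\id_{\mathcal C}$ is null as a
$\Z_{(p)}$-linear natural transformation. Then $v^{\nu(n+1)}$ is nullhomotopic on
$K(\mathcal C)/p$.
\end{corollary}

\begin{proof}
The identity is the unit in the monoidal $\infty$-category of $\Z_{(p)}$-linear
endofunctors of $\mathcal C$, so its endomorphisms form an $E_2$-algebra over
$\Z_{(p)}$. Proposition~\ref{prop:E2} gives an exact functor
$\Perf(\Z/p^{n+1})\to\mathrm{Fun}^{\mathrm{ex}}(\mathcal C,\mathcal C)$ sending
$\Z/p^{n+1}$ to the identity. By the multiplicativity of $K$-theory \cite{BGT},
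we obtain maps
\[
K(\mathcal C)\xrightarrow{1\otimes\id}K(\Z/p^{n+1})\otimes K(\mathcal C)
\longrightarrow K(\mathcal C)
\]
whose composite is the identity. By definition, $v^{\nu(n+1)}$ is null on the
middle term mod $p$.
\end{proof}

\section{Bott stability of rig-smooth schemes}

In this section we prove Theorem~\ref{thm:exponent} and
Theorem~\ref{thm:main}(1). Fix a regular noetherian ring $k$ of finite Krull
dimension. So as to include models, we let $R$ be any connective $E_1$-algebra
over $k$ such that $\pi_0R$ is left noetherian and $\bigoplus_i\pi_iR$ is a
finitely generated left $\pi_0R$-module. Definition~\ref{def:smooth} makes sense
for such $R$, and we prove Theorem~\ref{thm:exponent} in this generality.

Let $\Coh(R)\supset\Perf(R)$ consist of the modules $M$ with $\bigoplus_i\pi_iM$
finitely generated. These are almost perfect, so $\mathrm{Hom}(M,-)$ commutes
with filtered colimits of modules which are uniformly bounded above.

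\subsection{Examples of $a$-smooth algebras}

\begin{example}[Group rings]
Let $G$ be a finite group. The element $\sum_gg\otimes g^{-1}$ defines a bimodule
map $\Z[G]\to\Z[G]\otimes\Z[G]$, whose composite with multiplication is $|G|$.
So $\Z[G]$ is $|G|$-smooth over $\Z$.
\end{example}

\begin{example}[Hypersurfaces]\label{ex:hyper}
Let $P=k[x_1,\dots,x_e]$ and $R=P/f$, with $f$ a nonzerodivisor. The $R^e$-module
$R\otimes_PR=R^e\otimes_{P^e}P$ is perfect, and there is a cofiber sequence
$R\otimes_PR\to R\xrightarrow{\chi}R[2]$. Here $\chi$ is the Hochschild class of
the square-zero extension $P/f^2\to R$. The derivation $\partial/\partial x_i$
splits the pushout of this extension along $\partial f/\partial x_i$, so
$(\partial f/\partial x_i)\chi=0$. Hence $R$ is $a$-smooth for every integer $a$
in the ideal generated by $f$ and its partial derivatives.
\end{example}

\begin{lemma}\label{lem:generic}
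Let $\Spec(R)$ be an affine model with $R[1/p]$ smooth over $\Q_p$. Then $R$ is
$p^n$-smooth over $\Z_p$ for some $n$.
\end{lemma}

\begin{proof}
The ring $R^e$ again defines an affine model, and $R\in\Coh(R^e)$. Write $R$ as a
filtered colimit of perfect $R^e$-modules $P_\alpha$. By smoothness $R[1/p]$ is
perfect over $R^e[1/p]$, so the map $R\to R[1/p]$ lifts to some $P_\alpha[1/p]$.
For bounded $M$ we have
$\mathrm{Hom}_{R^e}(R,M[1/p])=\mathrm{Hom}_{R^e}(R,M)[1/p]$. Applying this to
$M=P_\alpha$ and to $M=R$, we find a map $R\to P_\alpha$ whose composite to $R$
is a power of $p$.
\end{proof}

\subsection{The singularity category}

\begin{construction}[The category $\mathcal S(R)$]
Let $\Perf_p(R)\subset\Coh_p(R)$ be the perfect and the coherent modules which
vanish after inverting $p$. Let $\mathcal S(R)$ be the idempotent completion of
$\Coh_p(R)/\Perf_p(R)$.

We have $K(\Perf_p(R))=K(R\on p)$ by localization. The $\infty$-category
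$\Coh_p(R)$ has a bounded $t$-structure with noetherian heart. By the theorem of
the heart \cite{Barwick, AGH} and d\'evissage \cite{Quillen}, its $K$-theory is
the $G$-theory of the ordinary ring $\pi_0(R)/p$. This gives a cofiber sequence
\begin{equation}\label{eq:loc}
K(R\on p)\to G(\pi_0(R)/p)\to K(\mathcal S(R)).
\end{equation}
\end{construction}

The next result should be compared with \cite[Prop.~4.1]{IT}. We need the
annihilation as a natural transformation. The full faithfulness in its proof is a
variant of an argument of Orlov \cite{Orlov}.

\begin{proposition}\label{prop:sing}
If $R$ is $a$-smooth over $k$, then $a\cdot\id_{\mathcal S(R)}$ is null as a
$k$-linear natural transformation.
\end{proposition}

\begin{proof}
Fix an infinite cardinal $\kappa\geq|k|,|\pi_0R|$. Let $\mathcal D$ consist of
the bounded $R$-modules whose homotopy groups have cardinality at most $\kappa$.
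Let $\mathcal P\subset\mathcal D$ be the thick subcategory generated by the free
modules of rank at most $\kappa$.

For a perfect $R^e$-module $P$, the functor $P\otimes_R-$ carries $\mathcal D$
into $\mathcal P$. It is enough to check this for $P=R^e$, when the functor is
$M\mapsto R\otimes_kM$. In that case it holds because $k$ has finite global
dimension, so that $M$ has a finite resolution by projective $k$-modules. By
hypothesis $a\cdot\id_{\mathcal D}$ factors $k$-linearly through such a functor.
Therefore $a\cdot\id$ is null on $\mathcal D/\mathcal P$.

It now suffices to show that $\Coh_p(R)/\Perf_p(R)\to\mathcal D/\mathcal P$ is
fully faithful. By Verdier's criterion, we must show that every map $M\to L$ with
$M\in\Coh_p(R)$ and $L\in\mathcal P$ factors through an object of $\Perf_p(R)$.

Consider the modules $L\in\mathcal D$ such that every map from a coherent module
to $L$ factors through a perfect module. They form the right orthogonal of
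$\Coh(R)$ in $\mathcal D/\Perf(R)$, hence a thick subcategory. This subcategory
contains the free modules, since a map from a coherent module to a free module
factors through a free module of finite rank. So it contains $\mathcal P$, and
our map factors as $M\to L'\to L$ with $L'$ perfect. Finally $p^j\cdot\id_M=0$
for some $j$, so $M\to L'$ lifts to the fiber of $p^j\colon L'\to L'$, which lies
in $\Perf_p(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Tensoring $k$ and $R$ with $\Z_{(p)}$ does not change $K(R\on p)$. We may thus
assume that $k$ is a $\Z_{(p)}$-algebra and that $a=p^n$. By
Proposition~\ref{prop:sing} and Corollary~\ref{cor:category}, $v^{\nu(n+1)}$ is
null on $K(\mathcal S(R))/p$. The middle term of \eqref{eq:loc} is a
$K(\F_p)$-module, so $v$ is null on it mod $p$. Hence $v^{\nu(n+1)+1}$ is null on
$K(R\on p)/p$. For $p\geq5$, we have $\nu(n+1)+1\leq3p^n$ by \eqref{eq:AKN}.
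\end{proof}

\begin{proposition}\label{prop:models}
Let $X$ be a model in which the closure of the nonsmooth locus of $X[1/p]$ does
not meet the special fiber. Then $K(X)$ and $\TC(X)$ are Bott stable. In
particular, Theorem~\ref{thm:main}(1) holds.
\end{proposition}

\begin{proof}
Removing this closure does not change $K(X\on p)$. By Zariski descent,
$K(X\on p)$ is then a finite limit of spectra $K(R\on p)$ with $R$ as in
Lemma~\ref{lem:generic}. Theorem~\ref{thm:exponent} shows that $v$ is nilpotent
on each of these mod $p$. We conclude by Lemmas~\ref{lem:thick}
and~\ref{lem:TC}.
\end{proof}

For a scheme $U$ of finite type over $\Q_p$, or over $\Z[1/p]$ with $p$ odd, we
have Thomason's spectral sequence \cite{Th85, TT90, CM}
\begin{equation}\label{eq:Thomason}
H^s_{\mathrm{et}}(U,\mu_{p^c}^{\otimes j})\ \Longrightarrow\
\pi_{2j-s}(\LK K(U)/p^c).
\end{equation}
The groups on the left are finite, and they vanish for $s$ large, independently
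of $j$.

\begin{proof}[Proof of Corollary~\ref{cor:structure}]
Let $N$ be as in Definition~\ref{def:stable}. If $x$ is a $v$-power torsion class
of degree $\geq0$, then $v^Nx$ has degree $\geq N$, so $v^{2N}x=0$. By
\eqref{eq:BCM}, the quotient by the torsion embeds in
$\bigoplus_{i\geq0}\pi_i(\LK K(X[1/p])/p)$. This is a finitely generated free
$\F_p[v]$-module by \eqref{eq:Thomason}. Hence the quotient is finitely generated
and free, and it splits off.
\end{proof}

\subsection{Lower bounds}\label{sec:lower}

The ring $\Z/p^n$ is $p^n$-smooth over $\Z_p$, and $\nu(n)\geq p^{n-1}$ for
$p\geq5$ by \eqref{eq:AKN}. This is the first optimality statement of the
introduction. Here is an example which is flat over $\Z_p$.

\begin{proposition}
Let $p$ be odd, let $n\geq2$ be even, and let $R=\Z_p[x]/(x^2-p^n)$. Then $R$ is
$p^n$-smooth over $\Z_p$. If $v^N$ kills $K_*(R\on p;\Z/p)$, then
$N\geq p^{n-2}$.
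\end{proposition}

\begin{proof}
The first claim is a case of Example~\ref{ex:hyper}. Suppose that $N<p^{n-2}$ and
put $i=N(p-1)$. The two maps $e_\pm\colon R\to\Z_p$, $x\mapsto\pm p^{n/2}$,
identify $R[1/p]$ with $\Q_p\times\Q_p$. By assumption, the class $v^N\cdot(1,0)$
lifts to some $\xi\in K_{2i}(R;\Z/p)$. As $K_{2i}(\Z_p;\Z/p)$ embeds in
$K_{2i}(\Q_p;\Z/p)$, we get $e_+\xi=v^N\cdot1$ and $e_-\xi=0$.

On $p$-complete, $p$-torsionfree quasisyntomic rings, the motivic filtration of
\cite{BMS} gives a natural map $K_{2i}(-;\Z/p)\to H^0(\F_p(i)(-))$. The image of
$v^N\cdot1$ over $\Z_p$ is nonzero, since over $\mathcal O_{\mathbb C_p}$ the map
is bijective and $K/p\simeq ku/p$. Thus $e_+$ and $e_-$ differ on
$H^0(\F_p(i))$.

On the other hand, syntomic cohomology mod $(p,v_1^{p^{n-2}})$ factors through
reduction mod $p^n$ by \cite[Th.~1.1]{HLS}. Since $i<(p-1)p^{n-2}$, so does
$\F_p(i)$. Modulo $p^n$, the maps $e_\pm$ are the composites of
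\[
R/p^n\to\Z/p^n[\lambda],\qquad x\mapsto p^{n/2}\lambda,
\]
with evaluation at $\lambda=\pm1$. These two evaluations induce the same map
$H^0(\F_p(i)(\Z_p\langle\lambda\rangle))\to H^0(\F_p(i)(\Z_p))$. Indeed, the
target embeds in $H^0(\Q_p,\mu_p^{\otimes i})$ by \cite[Th.~1.8]{BM}, and
$\mu_p^{\otimes i}$ is a constant sheaf on the connected scheme
$\Spec(\Z_p\langle\lambda\rangle[1/p])$. This is a contradiction.
\end{proof}

\section{The converse for complete intersections}\label{sec:converse}

In this section we prove Theorem~\ref{thm:main}(2). Starting from a Bott stable
local complete intersection which is not rig-smooth, we perturb its equations to
obtain a Bott stable projective model whose generic fiber has one singular point.
We then compare its Euler characteristic with that of a nearby smoothing.
Throughout, we test Bott stability on $\TC$, using Lemma~\ref{lem:TC}.

\subsection{Local constancy}

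By Burklund \cite[\S5]{Burklund}, we may fix $c$ and an $E_4$-ring structure on
$A=\Sph/p^c$. Fix also a class $w\in\pi_qA$, with $q>0$ even, which acts on $A$
as a $v_1$-self-map. By the same reference, $A/w^k$ is an $E_2$-algebra over $A$
for arbitrarily large $k$; call such $k$ \emph{admissible}. We use the following
case of the crystallinity theorem, with base ring $\Z_p$ and type $2$ complex
$A/w^k$.

\begin{theorem}[{Hahn--Levy--Senger, \cite[\S1.3]{HLS}}]\label{thm:HLS}
For each admissible $k$ there is an integer $m=m(k)$ such that the functor
$R\mapsto\TC(R)\otimes A/w^k$, from animated $\Z_p$-algebras to $E_1$-rings,
factors through $R\mapsto R\otimes_{\Z_p}\Z/p^m$.
\end{theorem}

Call two models $X,X'$ \emph{congruent mod $p^m$} if $X/p^m\simeq X'/p^m$ over
$\Z/p^m$. Suppose that this holds with $m\geq m(k)$. Theorem~\ref{thm:HLS} and
Zariski descent then identify $\TC(X)\otimes A/w^k$ with $\TC(X')\otimes A/w^k$
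as rings under $\TC(\Z_p)\otimes A/w^k$. In particular, their homotopy groups are
isomorphic as graded $\Z[w]$-modules.

\begin{proposition}\label{prop:open}
Let $X$ be a Bott stable model. There is an $m$ such that every model $X'$
congruent to $X$ mod $p^m$ is Bott stable and satisfies
$\pi_*(\LK\TC(X')\otimes A)\cong\pi_*(\LK\TC(X)\otimes A)$.
\end{proposition}

\begin{proof}
Put $M=\TC(X)\otimes A$ and $M_i=\pi_iM$, and define $M'$ and $M'_i$ likewise. We
have exact sequences
\begin{equation}\label{eq:ses}
0\to M_i/w^kM_{i-kq}\to\pi_i(M/w^k)\to M_{i-kq-1}[w^k]\to0.
\end{equation}
Let $N$ be as in Lemma~\ref{lem:thick}(2) for $M$. Choose an admissible $k>2N$
and put $D=N+kq$. For $i>D$ both outer terms of \eqref{eq:ses} are killed by
$w^N$. For the left term this is because each $x\in M_i$ has the same image in
the localization as $w^ky$, for some $y\in M_{i-kq}$. Thus $w^{2N}$ kills
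$\pi_i(M/w^k)$ for $i>D$.

Suppose that $m\geq m(k)$. Then $w^{2N}$ also kills $\pi_i(M'/w^k)$ for $i>D$,
and so it kills the outer terms of \eqref{eq:ses} for $M'$.

The right term shows that a class of $M'$ of degree $\geq N$ which is killed by
$w^{2N+1}$ is killed by $w^{2N}$. Applying this to multiples of a class by powers
of $w$, we see that all $w$-power torsion in degrees $\geq N$ is killed by
$w^{2N}$.

The left term shows that $w^{2N}M'_i\subset w^{2N+1}M'_{i-q}$ for $i>D$. Let
$I_i$ be the image of $M'_i$ in $\pi_i(M'[1/w])$. Then $I_i=wI_{i-q}$ for $i>D$,
so that
\[
\pi_i(M'[1/w])=\bigcup_{j\geq0}w^{-j}I_{i+jq}=I_i\qquad(i\geq D).
\]
Hence $X'$ is Bott stable. Moreover $D\geq2N$ does not depend on $X'$, and
\begin{equation}\label{eq:read}
\pi_i(M'[1/w])\cong w^DM'_i,\qquad \pi_i(M[1/w])\cong w^DM_i\qquad(i\geq D).
\end{equation}

It remains to compare the right-hand sides. Let $d$ be the dimension of the
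special fiber. Since $\TC/p$ is $(-1)$-connective on connective rings, Zariski
descent on the special fiber gives $M_i=M'_i=0$ for $i<-d-1$. Put $D'=D+q+Dq$,
and choose an admissible $k'$ with $k'q>D'+d+1$. By \eqref{eq:ses} we have
$M_i=\pi_i(M/w^{k'})$ for $i\leq D'$, and likewise for $M'$. If also
$m\geq m(k')$, it follows that $w^DM_i\cong w^DM'_i$ for $D\leq i<D+q$. We
conclude by \eqref{eq:read} and periodicity.
\end{proof}

\subsection{Euler characteristics}

\begin{lemma}\label{lem:euler}
Let $Y$ be a proper model whose generic fiber is a classical scheme, and let
$\chi(Y_{\overline\Q_p})$ be the \'etale Euler characteristic of its geometric
generic fiber. Then
\[
\sum_{i=0}^{q-1}(-1)^i\,\mathrm{length}\,\pi_i(\LK\TC(Y)\otimes A)
=-\frac{cq}{2}\,\chi(Y_{\overline\Q_p}).
\]
\end{lemma}

\begin{proof}
Consider the fiber of $\LK K\otimes A\to\LK\TC\otimes A$ on the \'etale site of
$Y$. It is a sheaf which is the limit of its Postnikov tower \cite[Th.~1.3]{CM}.
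It depends only on classical truncations \cite{DGM}. By \cite{CMM}, it commutes
with filtered colimits and vanishes on strictly henselian rings of residue
characteristic $p$. So its homotopy sheaves are torsion sheaves which vanish on
the special fiber, and by proper base change they have no cohomology. Together
with \eqref{eq:BCM}, this gives
\[
\LK\TC(Y)\otimes A\simeq\LK K(Y)\otimes A\simeq\LK K(Y[1/p])\otimes A.
\]

Multiplication by $w$ makes the spectral sequence \eqref{eq:Thomason} for
$Y[1/p]$ periodic in $j$, with period $q/2$. The sum in the lemma can therefore
be computed on the $E_2$-page, from $q/2$ consecutive values of $j$. Tate's
formula says that a finite $p$-primary $\mathrm{Gal}(\overline\Q_p/\Q_p)$-module
$V$ satisfies
$\sum_s(-1)^s\,\mathrm{length}\,H^s(\Q_p,V)=-\mathrm{length}\,V$. By the
Hochschild--Serre spectral sequence, each value of $j$ thus contributes
$-c\cdot\chi(Y_{\overline\Q_p})$.
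\end{proof}

\subsection{Perturbing the equations}

Let $T$ be a smooth separated $\Z_p$-scheme of finite type, and let $s$ be a
section of a vector bundle $\mathcal E$ on $T$. The derived zero locus $Z(s)$ is
a model. Sections which agree mod $p^m$ have zero loci which are congruent mod
$p^m$.

\begin{lemma}\label{lem:bertini}
Let $\mathcal J$ be an ideal sheaf on $T[1/p]$ such that $\mathcal J\mathcal E$
is globally generated. For every $m$ there is a section
$g\in p^mH^0(T,\mathcal E)$, lying in $\mathcal J\mathcal E$ over $T[1/p]$, such
that $s+g$ is transverse to zero on $T[1/p]\setminus V(\mathcal J)$.
\end{lemma}

\begin{proof}
Let $W$ be a finite-dimensional $\Q_p$-vector space of sections which generate
$\mathcal J\mathcal E$. The pairs $(y,g)$ with $y\notin V(\mathcal J)$, $g\in W$
and $s(y)+g(y)=0$ form an affine bundle over $T[1/p]\setminus V(\mathcal J)$. By
generic smoothness of the projection to $W$, transversality holds for all $g$ in
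a dense Zariski open subset of $W$. This subset meets $p^mH^0(T,\mathcal E)$,
because the latter contains a $\Z_p$-lattice of $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
We work over $\Z_p$. Suppose that $X$ is Bott stable and not rig-smooth. Then
there is a singular closed point $x\in X[1/p]$ whose closure $\bar x$ is finite
over $\Z_p$, and hence local.

\emph{Step 1: reduction to global equations.} Write $X=\Spec(P/I)$ with $P$ a
polynomial ring, so that $I/I^2$ is projective. After replacing $\Spec(P)$ by an
affine \'etale neighborhood $T$ of $X$, the module $I/I^2$ lifts to a vector
bundle $\mathcal E^\vee$ \cite[Tag 07M5]{Stacks}. Lift
$\mathcal E^\vee\to I/I^2$ to a map $s\colon\mathcal E^\vee\to I$, and shrink $T$
around $X$ so that $s$ is surjective. Then $s$ is a regular section with
$Z(s)=X$, and it is not transverse to zero at $x$.

Apply Lemma~\ref{lem:bertini} with $\mathcal J=\mathcal I_x^2$ and $m$ large. By
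Proposition~\ref{prop:open}, $X_1=Z(s+g)$ is Bott stable. It contains $\bar x$,
its generic fiber is smooth away from $x$, and $s+g$ is not transverse at $x$.
Let $T'\subset T$ be a standard smooth affine open subscheme which contains
$\bar x$ and on which $\mathcal E$ is free. Put $X_2=X_1\cap T'$. The models
$X_1\setminus\bar x$ and $X_2\setminus\bar x$ are Bott stable by
Proposition~\ref{prop:models}. The Mayer--Vietoris sequence for
$X_1=X_2\cup(X_1\setminus\bar x)$ and Lemma~\ref{lem:thick} show that $X_2$ is
Bott stable.

By construction, $X_2=Z(f_1,\dots,f_r)\subset\mathbb A^e_{\Z_p}$ for polynomials
$f_i$ whose Jacobian matrix has rank $<r$ at $x$. We have $r\leq e$, because $s$
is a regular section at $x$.

\emph{Step 2: compactification.} Choose $\delta\geq\max_i\deg f_i$ such that
$\mathcal I_x^2(\delta)$ is globally generated on $\mathbb P^e_{\Q_p}$. View
$f=(f_i)$ as a section of $\mathcal O(\delta)^r$ on $\mathbb P^e_{\Z_p}$. Apply
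Lemma~\ref{lem:bertini} with $\mathcal J=\mathcal I_x^2$ and $m$ large, and let
$Y$ be the zero locus of the perturbed section.

The open subscheme $Y_0=Y\cap\mathbb A^e$ is congruent to $X_2$ mod $p^m$, so it
is Bott stable by Proposition~\ref{prop:open}. The set $\bar x\subset Y_0$ is
closed in $Y$, and both $Y\setminus\bar x$ and $Y_0\setminus\bar x$ have smooth
generic fiber. By Proposition~\ref{prop:models} and Mayer--Vietoris, $Y$ is Bott
stable. Away from $x$, the generic fiber of $Y$ is smooth of dimension
$e-r\geq0$. It is therefore a classical complete intersection, and $x$ is its
only singular point.

\emph{Step 3: smoothing.} Apply Lemma~\ref{lem:bertini} to the equations of $Y$,
now with $\mathcal J$ the unit ideal. This gives a model $Y'$, congruent to $Y$
modulo as large a power of $p$ as we wish, whose generic fiber is a smooth
complete intersection of the same multidegree. By Proposition~\ref{prop:open} and
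Lemma~\ref{lem:euler},
\[
\chi(Y'_{\overline\Q_p})=\chi(Y_{\overline\Q_p}).
\]
Identify $\overline\Q_p$ with $\mathbb C$. For a projective complete intersection
with isolated singularities, one has \cite[Ch.~5, \S4]{Dimca}
\[
\chi(Y'_{\mathbb C})-\chi(Y_{\mathbb C})=(-1)^{e-r}\sum_y\mu(Y_{\mathbb C},y),
\]
where $y$ runs over the singular points and $\mu$ is the Milnor number. The sum
is nonempty, since it contains the points above $x$. Each of its terms is
positive: in dimension zero $\mu$ is the length minus one, and in positive
dimension $\mu$ is at least the Tjurina number \cite{LS}, which is nonzero at a
singular point. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{LMMT24}

\bibitem[AB19]{ACB} O.~Antol\'in-Camarena and T.~Barthel, \emph{A simple
universal property of Thom ring spectra}, J. Topol. \textbf{12} (2019).

\bibitem[AGH19]{AGH} B.~Antieau, D.~Gepner, and J.~Heller, \emph{$K$-theoretic
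obstructions to bounded $t$-structures}, Invent. Math. \textbf{216} (2019).

\bibitem[AKN24]{AKN} B.~Antieau, A.~Krause, and T.~Nikolaus, \emph{On the
$K$-theory of $\Z/p^n$}, arXiv:2405.04329.

\bibitem[Bar15]{Barwick} C.~Barwick, \emph{On exact $\infty$-categories and the
theorem of the heart}, Compos. Math. \textbf{151} (2015).

\bibitem[BCM20]{BCM} B.~Bhatt, D.~Clausen, and A.~Mathew, \emph{Remarks on
$K(1)$-local $K$-theory}, Selecta Math. \textbf{26} (2020).

\bibitem[BGT14]{BGT} A.~Blumberg, D.~Gepner, and G.~Tabuada, \emph{Uniqueness of
the multiplicative cyclotomic trace}, Adv. Math. \textbf{260} (2014).

\bibitem[BM23]{BM} B.~Bhatt and A.~Mathew, \emph{Syntomic complexes and $p$-adic
\'etale Tate twists}, Forum Math. Pi \textbf{11} (2023).

\bibitem[BMS19]{BMS} B.~Bhatt, M.~Morrow, and P.~Scholze, \emph{Topological
Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES
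\textbf{129} (2019).

\bibitem[Bur22]{Burklund} R.~Burklund, \emph{Multiplicative structures on Moore
spectra}, arXiv:2203.14787.

\bibitem[CLM76]{Cohen} F.~Cohen, T.~Lada, and J.~P. May, \emph{The homology of
iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976, Part III.

\bibitem[CM21]{CM} D.~Clausen and A.~Mathew, \emph{Hyperdescent and \'etale
$K$-theory}, Invent. Math. \textbf{225} (2021).

\bibitem[CMM21]{CMM} D.~Clausen, A.~Mathew, and M.~Morrow, \emph{$K$-theory and
topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. \textbf{34}
(2021).

\bibitem[DFST82]{DFST} W.~Dwyer, E.~Friedlander, V.~Snaith, and R.~Thomason,
\emph{Algebraic $K$-theory eventually surjects onto topological $K$-theory},
Invent. Math. \textbf{66} (1982).

\bibitem[DGM13]{DGM} B.~Dundas, T.~Goodwillie, and R.~McCarthy, \emph{The local
structure of algebraic $K$-theory}, Springer, 2013.

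\bibitem[Dim92]{Dimca} A.~Dimca, \emph{Singularities and topology of
hypersurfaces}, Springer, 1992.

\bibitem[Eis80]{Eisenbud} D.~Eisenbud, \emph{Homological algebra on a complete
intersection, with an application to group representations}, Trans. Amer. Math.
Soc. \textbf{260} (1980).

\bibitem[GH11]{GH} T.~Geisser and L.~Hesselholt, \emph{On the relative and
bi-relative $K$-theory of rings of finite characteristic}, J. Amer. Math. Soc.
\textbf{24} (2011).

\bibitem[HLS24]{HLS} J.~Hahn, I.~Levy, and A.~Senger, \emph{Crystallinity for
syntomic cohomology, \'etale cohomology, and algebraic $K$-theory},
arXiv:2409.20543.

\bibitem[HS98]{HS} M.~Hopkins and J.~Smith, \emph{Nilpotence and stable homotopy
theory II}, Ann. of Math. \textbf{148} (1998).

\bibitem[IT21]{IT} S.~Iyengar and R.~Takahashi, \emph{The Jacobian ideal of a
commutative ring and annihilators of cohomology}, J. Algebra \textbf{571}
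(2021); arXiv:1610.02599.

\bibitem[LMMT24]{LMMT} M.~Land, A.~Mathew, L.~Meier, and G.~Tamme, \emph{Purity
in chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc.
\textbf{37} (2024).

\bibitem[LS85]{LS} E.~Looijenga and J.~Steenbrink, \emph{Milnor number and
Tjurina number of complete intersections}, Math. Ann. \textbf{271} (1985).

\bibitem[LT19]{LT} M.~Land and G.~Tamme, \emph{On the $K$-theory of pullbacks},
Ann. of Math. \textbf{190} (2019).

\bibitem[Orl04]{Orlov} D.~Orlov, \emph{Triangulated categories of singularities
and D-branes in Landau--Ginzburg models}, Proc. Steklov Inst. Math. \textbf{246}
(2004).

\bibitem[Qui73]{Quillen} D.~Quillen, \emph{Higher algebraic $K$-theory I},
Lecture Notes in Math. 341, Springer, 1973.

\bibitem[R{\O}06]{RO} A.~Rosenschon and P.~A. {\O}stv{\ae}r, \emph{Descent for
$K$-theories}, J. Pure Appl. Algebra \textbf{206} (2006).

\bibitem[Sha69]{Shamash} J.~Shamash, \emph{The Poincar\'e series of a local
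ring}, J. Algebra \textbf{12} (1969).

\bibitem[Sta]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Tho85]{Th85} R.~Thomason, \emph{Algebraic $K$-theory and \'etale
cohomology}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985).

\bibitem[Tho86]{Th86} R.~Thomason, \emph{Bott stability in algebraic
$K$-theory}, Contemp. Math. \textbf{55}, Amer. Math. Soc., 1986.

\bibitem[TT90]{TT90} R.~Thomason and T.~Trobaugh, \emph{Higher algebraic
$K$-theory of schemes and of derived categories}, The Grothendieck Festschrift
III, Birkh\"auser, 1990.

\bibitem[Wei26]{Wei} C.~Wei, \emph{Algebraic and semi-topological
Quillen--Lichtenbaum comparisons for singular schemes}, arXiv:2604.27373.

\end{thebibliography}

\end{document}
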